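\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\diag}{diag}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\def\endproof{$\hfill \square$}

\begin{document}
\title{Purity for K3 surfaces and orthogonal Shimura varieties over regular bases}
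\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} Let $(R,\m)$ be a regular local ring of residue characteristic $p\ge 0$. If $\dim R\ge 3$, we prove that each morphism from $\Spec R\setminus\{\m\}$ to an integral canonical model of an orthogonal Shimura variety extends to $\Spec R$, and so does each polarized K3 surface whose degree is invertible in $R$. The ramification of $R$ is arbitrary and $R$ may have characteristic $p$; in this generality purity for abelian schemes fails in every dimension. If $R$ is strictly henselian of dimension $2$, $\m=(x,y)$, and $p\ne 2$, we show that purity for such K3 surfaces fails exactly when $p>0$ and $p\in(x^p,y^p,x^{p-1}y^{p-1})$. For degrees prime to $p$ this answers a question of Gabber and Vasiu, locally in the \'etale topology.

\bigskip\noindent
{\bf Key words:} purity, regular rings, K3 surfaces, Shimura varieties, Borcherds products, windows, and displays.

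\bigskip\noindent
{\bf MSC 2020:} 11G18, 14C17, 14G35, 14J28, and 14L05.

\section{Introduction}

For a noetherian local ring $(R,\m)$ we write $U=\Spec R\setminus\{\m\}$. Vasiu and Zink call $R$ {\it quasi-healthy} if each abelian scheme over $U$ extends uniquely to $\Spec R$ (see \cite{VZ}, Definition 2). We study the corresponding property for K3 surfaces. A {\it polarized K3 surface} of degree $2d$ over a scheme $T$ is a smooth proper algebraic space $X\to T$ whose geometric fibres are K3 surfaces, together with a section $\xi$ of $\Pic_{X/T}$ which is ample of square $2d$ on each geometric fibre.

\begin{df}\label{D1}
A noetherian local ring $R$ of depth at least $2$ is K3-quasi-healthy if each polarized K3 surface over $U$ whose degree is invertible in $R$ extends uniquely to a polarized K3 surface over $\Spec R$.
\end{df}

Regular local $\Q$-algebras of dimension at least $2$ are quasi-healthy by a theorem of Grothendieck \cite{G1}. In mixed characteristic $(0,p)$ there is the counterexample of Raynaud--Gabber (see \cite{dJO}, Section 6), and the positive results of \cite{VZ}, Theorem 3 and \cite{GV}, Theorem 1 impose a condition which forces $p\notin\m^{2p-2}$. Some restriction is needed in every dimension $r\ge 2$. Purity for abelian schemes fails over $\mathbb F_p[[T_1,\ldots,T_r]]$, and over $O[[T_2,\ldots,T_r]]$ if $O$ is a complete discrete valuation ring of index of ramification at least $p$ (cf. \cite{VZ}, Theorem 28 and \cite{GV}, Section 1).

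In a footnote to the introduction of \cite{GV}, Gabber and Vasiu record as an open problem the question of when purity holds for polarized K3 surfaces. Gatine \cite{Ga} recently proved an extension theorem for K3 surfaces with pointwise good reduction over smooth $O$-schemes, for $p>2$ and index of ramification at most $p-1$. He does not decide whether higher ramification gives an obstruction. We show that there is an obstruction, that it occurs only in dimension $2$, and that it is described by the following condition.

\begin{df}\label{D2}
A regular local ring is exceptional if it has dimension $2$ and residue characteristic $p>0$, and if $p\in(x^p,y^p,x^{p-1}y^{p-1})$ for a regular system of parameters $x,y$.
\end{df}

\noindent
For instance, all regular local $\mathbb F_p$-algebras of dimension $2$ are exceptional. The next theorem is proved in Subsections \ref{SK3} and \ref{Sb}.

\begin{thm}\label{T1}
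Let $R$ be a noetherian local ring of residue characteristic different from $2$.

\medskip
{\bf (a)} The ring $R$ is K3-quasi-healthy in each of the following cases:
\begin{itemize}
\item[(i)] $R$ is regular of dimension at least $3$;
\item[(ii)] $R$ is a complete intersection of dimension at least $4$;
\item[(iii)] $R$ is regular of dimension $2$ and is not exceptional.
\end{itemize}

{\bf (b)} If $R$ is exceptional and strictly henselian, then it is not K3-quasi-healthy.
\end{thm}

We deduce part (a) from a purity theorem for Shimura varieties which holds for all primes, including $2$. It is proved in Section \ref{Sext} and Subsection \ref{Sb}. Let $\mathbb H$ denote the hyperbolic plane.

\begin{thm}\label{T2}
Let $p$ be a prime. Let $L$ be an even lattice of signature $(n,2)$, $n\ge 1$, which is self-dual at $p$. Let $\cS$ be the integral canonical model over $\Z_{(p)}$ of the Shimura variety of $\GSpin(L)$ or $\SO(L)$, with sufficiently small level away from $p$. Let $R$ be a noetherian local $\Z_{(p)}$-algebra.

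\medskip
{\bf (a)} If $R$ satisfies one of the conditions (i) to (iii), then each morphism $U\to\cS$ extends uniquely to $\Spec R$.

\smallskip
{\bf (b)} If $R$ is exceptional and strictly henselian and if $L$ contains $\mathbb H^2\oplus\langle 2\rangle$, then some morphism $U\to\cS$ does not extend.
\end{thm}

Part (a) passes at once to all schemes which are finite over $\cS$, such as special cycles and the normalizations of $\cS$ at deeper levels at $p$. Two global consequences are proved in Subsection \ref{Scor}.

\begin{cor}\label{C1}
Let $T$ be a regular noetherian scheme. Let $T_0$ be an open subscheme which contains all points of codimension at most $1$ and all points with exceptional local ring (for instance, this holds if $T\setminus T_0$ has codimension at least $3$). Then each polarized K3 surface over $T_0$ whose degree is invertible on $T$ extends uniquely to $T$. If $T$ is a $\Z_{(p)}$-scheme, then each morphism $T_0\to\cS$ extends uniquely to $T$.
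\end{cor}

\begin{cor}\label{C2}
Let $k$ be an algebraically closed field of characteristic $p$. Let $Z$ be a simply connected projective variety over $k$ of Picard number $1$ and dimension at least $2$, for instance $\PP^r_k$ with $r\ge 2$. Then each morphism $Z\to\cS_k$ is constant, and each polarized K3 surface over $Z$ of degree prime to $p$ is constant.
\end{cor}

The dimension bounds in (i), (ii), and Corollary \ref{C2} are optimal (see Subsection \ref{Sb}). We do not settle the case of K3 surfaces whose degree is divisible by the residue characteristic. The passage from Theorem \ref{T2} to Theorem \ref{T1} uses the good reduction criterion of Bragg--Yang \cite{BY} and D'Addezio--van Hoften \cite{DH}, which assumes that the degree is prime to $p$.

Case (iii) is a consequence of \cite{VZ}, Theorem 3 and of the works just cited; the new statements are (i), (ii), and (b). For (i) and (ii) we use no theory of $p$-divisible groups. We show that on a finite \'etale cover of $\cS$ the Hodge bundle $\lambda$ satisfies a relation
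$$\lambda^2+\sum_j c_jN_j^2=0,$$
where the $N_j$ are line bundles and $c_j>0$. On a blow-up of $\Spec R$ which resolves a morphism $U\to\cS$, all these line bundles come from exceptional divisors. The local intersection form on such divisors is semi-definite, and if $\dim R\ge 3$ it is computed on a $2$-cycle of the closed fibre. Hence each term of the relation contributes zero, and this forces the morphism to contract the closed fibre.

The ingredients of this argument have well-known sources. Borcherds products were applied to complete families of K3 surfaces in \cite{BKPS}, and in characteristic $p$ by Maulik \cite{Mau}. Self-intersections of special divisors were computed by Kudla \cite{Ku}. The local index inequality goes back to Mumford and Lipman (see \cite{Li1}, and compare \cite{BFF} for higher dimensions). Blow-ups were used to study purity in \cite{FC}, Chapter V and in \cite{GV}.

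For (b) we deform the supersingular pencil of Moret-Bailly \cite{MB1} by means of an explicit window. This gives principally polarized abelian {\it surfaces} which do not extend. For $p$-divisible groups and abelian schemes of unrestricted dimension, \cite{VZ}, Theorem 28 treats three classes of exceptional rings. For $p$-divisible groups, the case of all henselian exceptional rings is announced in \cite{GV}, Section 1.

Section 2 collects the facts we need on local rings and Shimura varieties. Section 3 proves the index inequality and the quadratic relation. Sections 4 and 5 extend morphisms and K3 surfaces (respectively). Section 6 constructs the counterexamples.

\section{Preliminaries}

\subsection{Local rings}\label{Sloc}

Let $R$ be regular of dimension $2$ and residue characteristic $p$. The ideal $(x^p,y^p,x^{p-1}y^{p-1})$ lies in $\m^p$. If $p\in\m^p$, then it is generated by $\m^{2p-2}$ and the $p$-th powers of all elements of $\m$. Thus Definition \ref{D2} does not depend on the choice of $x,y$.

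For a noetherian local ring $R$ we choose a flat local $R$-algebra $R'$ which is noetherian and complete, which has maximal ideal $\m R'$, and whose residue field is algebraically closed. Its punctured spectrum $U'$ maps onto $U$. Each of the conditions (i) to (iii) passes from $R$ to $R'$ and to the strict henselization of $R$.

\begin{lemma}\label{Laff}
Assume that $R$ has depth at least $2$. A morphism $f$ from $U$ to a separated scheme extends to $\Spec R$ if and only if the image of $U'$ lies in an affine open subscheme. The extension is unique.
\end{lemma}
{\bf Proof.} The schemes $U$ and $U'$ have the same image. The image of a local scheme lies in each open neighbourhood of the image of its closed point. The lemma now follows from $H^0(U,\cO_U)=R$.\endproof

\medskip
If $R$ is strictly henselian and satisfies one of (i) to (iii), then
\begin{equation}\label{Epure}
U\text{ is connected and simply connected, and }\Pic U=0,
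\end{equation}
cf. \cite{G2}, Expos\'e X, Theorem 3.4 and Expos\'e XI, Theorem 3.13.

\subsection{Orthogonal Shimura varieties}\label{Ssh}

Let $L$ be an even lattice of signature $(n,2)$, $n\ge 1$, with quadratic form $Q(v)=(v,v)/2$. Let $\cD$ be the space of isotropic lines $\C z\subset L_{\C}$ with $(z,\bar z)<0$. Both $(\SO(L_{\Q}),\cD)$ and $(\GSpin(L_{\Q}),\cD)$ are Shimura data with reflex field $\Q$. For a neat level $K$, let $\Sh_K$ be the canonical model over $\Q$. Let $\omega$ be the automorphic line bundle on $\Sh_K$ whose fibre at $\C z$ is $\C z$. The sections of $\omega^w$ over $\C$ are the modular forms of weight $w$.

Assume that $L$ is self-dual at $p$. Let $K=K_pK^p$, where $K_p$ is the hyperspecial subgroup defined by $L$ and $K^p$ is sufficiently small. We use the following facts (see \cite{Ki}, \cite{M2}, Section 4, and for $p=2$ also \cite{KM} and \cite{AGHM}, Section 4).

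\begin{itemize}
\item[(S1)] The integral canonical model $\cS_K$ of $\Sh_K$ is smooth and quasi-projective over $\Z_{(p)}$. The morphisms given by shrinking $K^p$, and the morphisms from the $\GSpin$ models to the $\SO$ models, are finite, \'etale, and surjective.
\item[(S2)] In the $\GSpin$ case the Kuga--Satake abelian scheme defines a finite morphism $\cS_K\to\cA$. Here $\cA$ is a moduli scheme over $\Z_{(p)}$ of polarized abelian schemes of some dimension $g$ with a level structure prime to $p$.
\end{itemize}

Let $\lambda$ be the determinant of the Hodge bundle of $\cA$. It is ample (cf. \cite{MB2}, Chapter IX), and so is its pull back to $\cS_K$, also denoted by $\lambda$. If $\mathcal H$ is the first de Rham cohomology of the Kuga--Satake abelian scheme over $\Sh_K$, then Clifford multiplication gives an isomorphism $\omega\otimes(\mathcal H/\mathrm{Fil}^1)\cong\mathrm{Fil}^1$. Taking determinants and using the polarization we get
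\begin{equation}\label{Elam}
\lambda^{\otimes 2}\cong\omega^{\otimes g}\quad\text{over }\Sh_K.
\end{equation}

\section{Squares of divisors}

\subsection{Exceptional divisors}

Let $R$ be a complete noetherian local domain of dimension $r\ge 2$ with residue field $k$. Let $Y$ be the blow-up of an $\m$-primary ideal $I$. Let $F$ be the effective Cartier divisor defined by $I\cO_Y$ and let $H=\cO_Y(-F)$. Then $H$ is ample and $Y\setminus F=U$. The irreducible components of $F$ are projective varieties of dimension $r-1$ over $k$. As $R$ is a quotient of a regular ring, the intersection theory of \cite{Fu}, Chapter 2 and Section 20.1 applies to $Y$. For Cartier divisors $D,D'$ on $Y$ supported on $F$ we set
$$\langle D,D'\rangle=-\deg_k\bigl(c_1(\cO(D'))\,c_1(H)^{r-2}\cap[D]\bigr),$$
where the zero-cycle is taken on $F$.

\begin{lemma}\label{Lindex}
{\bf (a)} The form $\langle\;,\;\rangle$ is symmetric and positive semi-definite.

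\smallskip
{\bf (b)} Let $r\ge 3$ and let $\zeta=c_1(H)^{r-3}\cap[F]$, the class of a $2$-cycle on $F$. Then $\langle D,D\rangle=\deg_k(c_1(\cO(D))^2\cap\zeta)$.
\end{lemma}
{\bf Proof.} For two Cartier divisors on $Y$ we have $D\cdot[D']=D'\cdot[D]$ in the Chow group of the intersection of their supports, cf. \cite{Fu}, Theorem 2.4. This gives the symmetry. It also gives $-c_1(H)\cap[D]=c_1(\cO(D))\cap[F]$ on $F$, which implies (b).

We prove that $\langle D,D\rangle\ge 0$ by induction on $r$. Let $r=2$. We choose a resolution of singularities $\tilde Y\to Y$, cf. \cite{Li2}. It is proper and birational over the normalization of $R$. By the projection formula, $-\langle D,D\rangle$ is the self-intersection number of the pull back of $D$. This number is at most $0$, as the intersection form on the exceptional curves of $\tilde Y$ is negative definite (cf. \cite{Li1}, Lemma 14.1).

Let $r\ge 3$. We choose $e>0$ and a section of $H^e$ which does not vanish at any generic point of $F$. Let $\sum_i e_i[Y_i]$ be its divisor, with $e_i>0$ and $Y_i$ integral. No $Y_i$ lies in $F$. Therefore $Y_i$ is the blow-up of $I$ in $\Spec R/\mathfrak p_i$ for a prime $\mathfrak p_i$ of height $1$, and $\dim R/\mathfrak p_i=r-1$. Commutativity gives
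$$e\,c_1(H)\cap[D]=\sum_i e_i[D|_{Y_i}]$$
on $F$. Thus $e\langle D,D\rangle=\sum_ie_i\langle D|_{Y_i},D|_{Y_i}\rangle\ge 0$.\endproof

\subsection{Special divisors}

Let $b\ge 1$ and let $\Lambda$ be the even unimodular lattice of signature $(24b+2,2)$. We write $V=\Lambda_{\Q}$, $G=\SO(V)$, and $\hat\Lambda=\Lambda\otimes\hat{\Z}$. For $g\in G(\mathbb A_f)$ the lattice $\Lambda_g=V\cap g\hat\Lambda$ is even and unimodular, and therefore it is isomorphic to $\Lambda$. We fix $N\ge 3$ with $N^2>4b$. Let $K\subset G(\mathbb A_f)$ be the neat subgroup of elements which preserve $\hat\Lambda$ and act trivially on $\Lambda/N\Lambda$. Let $S=\Sh_K$.

Consider a pair $(v,g)$, where $v$ is a primitive vector of $\Lambda_g$ with $0<Q(v)\le b$. Let $G_v=\SO(v^\perp)$ and let $\cD_v\subset\cD$ be the set of lines orthogonal to $v$. Let $S(v,g)$ be the Shimura variety of $(G_v,\cD_v)$ of level $G_v(\mathbb A_f)\cap gKg^{-1}$. The rule $[z,h]\mapsto[z,hg]$ defines a finite unramified morphism $S(v,g)\to S$ over $\Q$ (cf. \cite{Ku}). Let $D(v,g)$ be its image.

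\begin{lemma}\label{Lspecial}
{\bf (a)} The morphism $S(v,g)\to S$ is a closed immersion. The normal bundle of the smooth divisor $D(v,g)_{\C}$ is $\omega^{-1}$.

\smallskip
{\bf (b)} Two divisors $D(v,g)_{\C}$ which have a common component are equal.
\end{lemma}
{\bf Proof.} For the first assertion it suffices to check injectivity on complex points. Let $z,z'\in\cD_v$ and $h,h'\in G_v(\mathbb A_f)$. Assume that $\gamma z=z'$ and $\gamma hg=h'g\kappa$ with $\gamma\in G(\Q)$ and $\kappa\in K$. Then
$$(h'g)^{-1}(\gamma v-v)=(\kappa-1)g^{-1}v\in N\hat\Lambda,$$
and thus $Q(\gamma v-v)\in N^2\Z$. Both $v$ and $\gamma v$ lie in the orthogonal complement of $z'$ in $V_{\mathbb R}$, which is positive definite. Therefore $0\le Q(\gamma v-v)\le 4b<N^2$, and we get $\gamma v=v$. Hence $\gamma\in G_v(\Q)$ and $g\kappa g^{-1}=h'^{-1}\gamma h\in G_v(\mathbb A_f)$, i.e. $[z,h]=[z',h']$.

The linear form $(v,\cdot)$ is a $G_v(\mathbb R)$-invariant section of $\omega^{-1}$ over $\cD$ with divisor $\cD_v$. It identifies the normal bundle with $\omega^{-1}$ holomorphically. The boundaries of the Baily--Borel compactifications of $S(v,g)_{\C}$ and $S_{\C}$ have codimension at least $2$. Thus on these varieties each holomorphic section of an algebraic line bundle is algebraic (cf. \cite{Se}). This proves (a).

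Let $[z,hg]=[z',h'g']$ be a very general point of a common component of $D(v,g)_{\C}$ and $D(v',g')_{\C}$. Then $V\cap z^\perp=\Q v$. Choose $\gamma\in G(\Q)$ with $\gamma z=z'$ and $\gamma hg\in h'g'K$. The vectors $\gamma v$ and $v'$ are proportional and both are primitive in $\Lambda_{h'g'}$. So $v'=\pm\gamma v$, and
$$D(v',g')=D(v',h'g')=D(\gamma v,\gamma hg)=D(v,hg)=D(v,g).$$
This proves (b).\endproof

\begin{prop}\label{Prel}
There exist divisors $D_1,\ldots,D_m$ on $S$ and positive rational numbers $c_j$ such that in $\CH^2(S)_{\Q}$ we have
$$c_1(\omega)^2+\sum_jc_jD_j^2=0.$$
\end{prop}
{\bf Proof.} The modular form
$$\Delta^{-b}=q^{-b}\prod_{i\ge 1}(1-q^i)^{-24b}=\sum_{i\ge -b}c(i)q^i$$
has weight $-12b$, and $c(i)$ is a positive integer for all $i\ge -b$. By \cite{Bo}, Theorem 10.1 it gives a modular form $\Psi$ of weight $c(0)/2$ on a component $\cD^+$ of $\cD$, for the stabilizer of $\cD^+$ in $\mathrm O(\Lambda)$ and a character of finite order. The divisor of $\Psi$ is supported on the $\cD_v$ with $v\in\Lambda$ primitive and $Q(v)>0$, and its multiplicity along $\cD_v$ is $\sum_{t\ge 1}c(-t^2Q(v))$. This number depends only on $Q(v)$. It is positive if $Q(v)\le b$ and zero otherwise.

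Each component of $S(\C)$ is the quotient of a component of $\cD$ by a torsion free subgroup of some $\mathrm O(\Lambda_g)\cong\mathrm O(\Lambda)$. A fixed power of $\Psi$, taken on each component, is thus an algebraic section of $\omega^w$ over $S_{\C}$ for some $w>0$. Let $D_1,\ldots,D_m$ be the distinct divisors $D(v,g)$. By Lemma \ref{Lspecial} (b) they are finite in number and the divisor of our section is $\sum_ja_jD_{j,\C}$ with $a_j>0$. By Lemma \ref{Lspecial} (a) we have $D_{j,\C}^2=-c_1(\omega)D_{j,\C}$. Therefore
$$w\,c_1(\omega)^2=\sum_ja_j\,c_1(\omega)D_{j,\C}=-\sum_ja_jD_{j,\C}^2.$$
As $\CH^2(S)_{\Q}\to\CH^2(S_{\C})_{\Q}$ is injective, the proposition follows.\endproof

\begin{cor}\label{Crel}
Let $\cS$ be as in Theorem \ref{T2}. There exist a $\GSpin$ model $\cS'$ which is a finite \'etale cover of $\cS$, line bundles $N_1,\ldots,N_m$ on $\cS'$, and positive rational numbers $c_j$ with the following property. For each integral projective surface $Z$ over a field and each morphism $Z\to\cS'$ we have
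\begin{equation}\label{Erel}
(\lambda^2\cdot Z)+\sum_jc_j(N_j^2\cdot Z)=0.
\end{equation}
\end{cor}
{\bf Proof.} For $b$ large, $L$ embeds into $\Lambda$ (cf. \cite{Ni}, Corollary 1.12.3). As $L\otimes\Z_p$ is self-dual, it is an orthogonal direct summand of $\Lambda\otimes\Z_p$. Thus the hyperspecial subgroup of $\GSpin(L)$ preserves $\Lambda\otimes\Z_p$. We choose $N$ prime to $p$. After shrinking the level away from $p$, we obtain a cover $\cS'$ as in (S1) and a morphism $\cS'_{\Q}\to S$ under which $\omega$ pulls back to $\omega$.

We pull back the line bundles $\cO(D_j)$ and extend them to line bundles $N_j$ on the regular scheme $\cS'$. By Proposition \ref{Prel} and (\ref{Elam}), after rescaling the $c_j$ the class
$$c_1(\lambda)^2+\sum_jc_j\,c_1(N_j)^2$$
vanishes in $\CH^2(\cS'_{\Q})_{\Q}$. Specialization of cycles commutes with Chern classes (cf. \cite{Fu}, Section 20.3), so the class also vanishes in $\CH^2(\cS'_{\mathbb F_p})_{\Q}$. Hence it vanishes on $\cS'_k$ for each field $k$ over $\Z_{(p)}$. As $\cS'_k$ is smooth, its Chow ring acts on the Chow groups of each $k$-variety which maps to it (cf. \cite{Fu}, Chapter 8). This gives (\ref{Erel}).\endproof

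\section{Extending morphisms to integral models}\label{Sext}

In this section we prove Theorem \ref{T2} (a). Let $f:U\to\cS$ be a morphism. By Lemma \ref{Laff} we can assume that $R=R'$. By (\ref{Epure}) the morphism $f$ lifts to the cover of Corollary \ref{Crel}. Thus we can also assume that $\cS=\cS'$. Let $A$ be the pull back to $U$ of the Kuga--Satake abelian scheme. We have to show that $f(U)$ lies in an affine open subscheme of $\cS$.

\subsection{The cases (i) and (ii)}

We fix a prime $\ell\ne p$. By (\ref{Epure}), all the group schemes $A[\ell^i]$ are constant and the line bundles $f^*\lambda$ and $f^*N_j$ are trivial.

Let $R_1$ be the quotient of $R$ by a minimal prime. It has dimension $r\ge 3$. Let $U_1$ be its punctured spectrum and let $\bar{\cS}$ be a projective compactification of $\cS$ over $\Z_{(p)}$. The closure of the graph of $f|_{U_1}$ in $\Spec R_1\times\bar{\cS}$ is dominated by the blow-up $Y$ of an ideal primary to the maximal ideal (cf. \cite{RG}, Part I, Corollary 5.7.12). So $f|_{U_1}$ extends to $\varphi:Y\to\bar{\cS}$.

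We check that $\varphi(Y)\subset\cS$. Let $y$ be a point of the exceptional divisor $F$. Let $O$ be a discrete valuation ring which dominates $\cO_{Y,y}$ and has the same field of fractions. The criterion of N\'eron--Ogg--Shafarevich shows that the generic fibre of $A_{U_1}$ extends to an abelian scheme over $O$. Its polarization and level structure extend as well. The resulting morphism $\Spec O\to\cA$ lifts to $\cS$ by (S2), compatibly with $f$ at the generic point. As $\bar{\cS}$ is separated, we get $\varphi(y)\in\cS$.

The line bundles $\varphi^*\lambda$ and $\varphi^*N_j$ are trivial on $Y\setminus F$. We can therefore write
$$\varphi^*\lambda=\cO(B_0),\qquad\varphi^*N_j=\cO(B_j),$$
where the $B_j$ are Cartier divisors supported on $F$. The class $\zeta$ of Lemma \ref{Lindex} (b) is a linear combination of integral projective surfaces over the residue field. Applying (\ref{Erel}) to each of them we find
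$$\langle B_0,B_0\rangle+\sum_{j\ge 1}c_j\langle B_j,B_j\rangle=0.$$
Each term is non-negative by Lemma \ref{Lindex} (a). Thus $\langle B_0,B_0\rangle=0$, and the Cauchy--Schwarz inequality gives $\langle F,B_0\rangle=0$. If $[F]=\sum_i e_i[F_i]$ with $F_i$ integral and $e_i>0$, this says that
\begin{equation}\label{Ezero}
\sum_ie_i\,(\varphi^*\lambda\cdot H^{r-2}\cdot F_i)=0.
\end{equation}

If $\varphi(F_i)$ is a point, then the $i$-th term of (\ref{Ezero}) is zero. Otherwise some power of the ample bundle $\lambda$ has a section whose pull back to $F_i$ vanishes somewhere but not everywhere, and the $i$-th term is positive. We conclude that $\varphi(F)$ is a finite set.

As $\cS$ is quasi-projective, the finite sets obtained in this way from all minimal primes of $R$ lie in a single affine open subscheme $\mathcal W$. For each $R_1$ the closed subset $Y\setminus\varphi^{-1}(\mathcal W)$ misses the closed fibre of the proper $R_1$-scheme $Y$, and hence it is empty. Thus $f(U)\subset\mathcal W$.\endproof

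\subsection{The case (iii)}

If $R$ is a $\Q$-algebra, then $A$ extends to $\Spec R$ by \cite{G1}, Section 4. Otherwise $R$ has mixed characteristic, since it is not exceptional. We write $R=W(k)[[T_1,T_2]]/(p-h)$ with $h\in(T_1,T_2)$. Let $J=(T_1^p,T_2^p,T_1^{p-1}T_2^{p-1})$. If $h\in pg+J$ for a power series $g$, then $g$ has no constant term and $p(1-g)\in JR$; so $R$ would be exceptional. Thus $h\notin(p)+J$. Under this condition \cite{VZ}, Theorem 3 states that each abelian scheme over $U$ extends to $\Spec R$.

In both cases the polarization of $A$ extends (cf. \cite{Ra}, Chapter IX, Corollary 1.4), and so does the level structure. Hence the image of $U$ in $\cA$ lies in an affine open subscheme. Its inverse image in $\cS$ is affine by (S2). This completes the proof of Theorem \ref{T2} (a).\endproof

\section{Extending K3 surfaces}

\subsection{The period morphism}\label{Sper}

Let $p$ be a prime which does not divide $2d$. Polarized K3 surfaces of degree $2d$ form a separated Deligne--Mumford stack of finite type over $\Z_{(p)}$ (cf. \cite{Ri}). In particular their schemes of isomorphisms are finite.

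Let $(X,\xi)$ be one of them over a connected base. If $\xi$ is divisible by $e$ on one geometric fibre, then $e$ is prime to $p$ and the class of $\xi$ in the second cohomology with coefficients in $\mu_e$ vanishes everywhere. The Kummer sequence shows that $\xi$ is uniquely divisible by $e$. So we can always assume that $\xi$ is primitive on all geometric fibres.

Let $L=E_8^2\oplus\mathbb H^2\oplus\langle 2d\rangle$. It has signature $(19,2)$ and is self-dual at $p$. Let $\cS=\cS_K$ be the $\SO(L)$ model with $K^p$ small. Let $\cM$ be the algebraic space over $\Z_{(p)}$ of K3 surfaces equipped with a primitive nef class of square $2d$, an orientation, and a level $K$ structure. The last two data form a finite \'etale cover of the base. Let $\cM^\circ\subset\cM$ be the dense open subspace where the class is ample. We use the following results.

\begin{itemize}
\item[(P1)] There is an \'etale period morphism $\iota:\cM\to\cS$ whose restriction to $\cM^\circ$ is an open immersion. It is surjective in characteristic $0$. For $\ell\ne p$ the primitive $\ell$-adic cohomology of the universal surface is the pull back of a local system on $\cS$. See \cite{M1}, Section 5 and \cite{Mat}, Section 4.
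\item[(P2)] Let $p>2$ and let $\mathcal K$ be a finite extension of $W(\bar{\mathbb F}_p)[1/p]$. Let $X$ be a K3 surface over $\mathcal K$ which has a polarization of degree prime to $p$ and whose second $\ell$-adic cohomology is unramified for some $\ell\ne p$. Then after a finite extension of $\mathcal K$ the surface $X$ has a smooth proper model in the category of algebraic spaces. This is \cite{BY}, Theorem 8.10; its hypothesis on Hecke orbits is proved in \cite{DH}.
\end{itemize}

The first part of the next lemma is obtained from (P2) as in \cite{Mat}, Theorem 4.1.

\begin{lemma}\label{Lper}
The morphism $\iota$ is surjective, and $\iota^{-1}(\iota(\cM^\circ))=\cM^\circ$.
\end{lemma}
{\bf Proof.} The image of $\iota$ is open and contains $\cS_{\Q}$. Thus it suffices to show that it contains each $s\in\cS(\bar{\mathbb F}_p)$. As $\cS$ is smooth, we can lift $s$ to a $W(\bar{\mathbb F}_p)$-valued point whose generic point lies in the dense open subscheme $\iota(\cM^\circ)$. By (P1) the corresponding polarized K3 surface has unramified cohomology. By (P2) it has a smooth proper model over a finite extension. After finitely many flops the polarization specializes to a nef class (cf. \cite{LM}, Section 4). This class is primitive because $p\nmid d$. The orientation and the level structure extend. We obtain a point of $\cM$ above $s$.

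Let $\cM_1=\iota^{-1}(\iota(\cM^\circ))$. By (P1) there is a retraction $\rho:\cM_1\to\cM^\circ$. Given a point of $\cM_1$, we choose a trait with algebraically closed residue field which is centred at this point and whose generic point lies in $\cM^\circ$. This trait and its composite with $\rho$ define two families $(X_1,\xi_1)$ and $(X_2,\xi_2)$ with isomorphic generic fibres, and $\xi_2$ is ample. The graph of the isomorphism specializes to an algebraic correspondence between the special fibres. It induces an isometry of the second $\ell$-adic cohomology groups which maps $\xi_1$ to $\xi_2$ and divisor classes to divisor classes.

If $\xi_1$ is not ample on the special fibre, then it is orthogonal to a $(-2)$-curve. So $\xi_2$ is orthogonal to a divisor class $\delta$ with $\delta^2=-2$. By Riemann--Roch one of $\pm\delta$ is effective, which contradicts the ampleness of $\xi_2$. Thus $\cM_1=\cM^\circ$.\endproof

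\subsection{Proof of Theorem \ref{T1} (a)}\label{SK3}

Let $(X,\xi)$ be a polarized K3 surface over $U$ of degree $2d$ invertible in $R$. Schemes of isomorphisms are affine over the base, and $H^0(U\otimes_RB,\cO)=B$ for each flat $R$-algebra $B$. Hence isomorphisms extend uniquely from $U\otimes_RB$ to $\Spec B$. This proves the uniqueness of extensions. It also shows that their existence is local in the \'etale topology. So we can assume that $R$ is strictly henselian and that $\xi$ is primitive.

Let $p$ be the residue characteristic of $R$ if it is positive, and any prime not dividing $2d$ otherwise. By (\ref{Epure}) the pair $(X,\xi)$ comes from a morphism $f:U\to\cM^\circ$. By Theorem \ref{T2} (a) the morphism $\iota\circ f$ extends to $\Spec R$. As $\iota$ is \'etale and surjective, this extension lifts to $f':\Spec R\to\cM$. By Lemma \ref{Lper} we have $f'(U)\subset\cM^\circ$, and therefore $f'|_U=f$.

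It remains to show that the family $(X',\xi')$ defined by $f'$ is polarized at the closed point. If it is not, then the geometric closed fibre contains a $(-2)$-curve $C$ orthogonal to $\xi'$. The locus to which $\cO(C)$ deforms is defined by one equation (cf. \cite{De}, Proposition 1.5). Thus $\cO(C)$ extends to the family over $R'/(t)$ for some non-unit $t\in R'$. As $\dim R'\ge 2$, the scheme $\Spec R'/(t)$ meets $U'$. So on some geometric fibre over $U$ the ample class $\xi$ is orthogonal to a class of square $-2$. This contradicts Riemann--Roch as before.\endproof

\subsection{Proofs of Corollaries \ref{C1} and \ref{C2}}\label{Scor}

For Corollary \ref{C1}, we enlarge $T_0$ to a maximal open subscheme to which the given surface or morphism extends. Assume that $T\setminus T_0$ has a generic point $t$. The ring $\cO_{T,t}$ satisfies (i) or (iii), and its punctured spectrum maps to $T_0$. By Theorem \ref{T1} (a) or \ref{T2} (a) the object extends to $\Spec\cO_{T,t}$. By finite presentation it extends to a neighbourhood of $t$, compatibly with the given object over $T_0$. This contradicts maximality. Uniqueness follows as in the local case.

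For Corollary \ref{C2}, we lift the morphism to the cover $\cS'$ of Corollary \ref{Crel}. Let $H$ be an ample class on $Z$. The pull backs of $\lambda$ and $N_j$ are numerically equivalent to $a_0H$ and $a_jH$ for some rational numbers $a_j$. Applying (\ref{Erel}) to a surface in $Z$ we get $a_0^2+\sum_{j\ge 1}c_ja_j^2=0$. Thus $a_0=0$, and the morphism is constant because $\lambda$ is ample. As $Z$ is simply connected, a primitively polarized K3 surface over $Z$ comes from a morphism $Z\to\cM^\circ_k\subset\cS_k$. Hence it is constant as well.\endproof

\section{Regular rings which are not K3-quasi-healthy}

In this section $p$ is an arbitrary prime, $k=\bar{\mathbb F}_p$, and $W=W(k)$. Let $N\ge 3$ be prime to $p$. Let $\cA_2$ be the moduli scheme over $\Z_{(p)}$ of principally polarized abelian surfaces with level $N$ structure.

\subsection{A deformation of the Moret-Bailly pencil}

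Let $s,t$ be the homogeneous coordinates of $\PP^1_W$. Consider the total space of the vector bundle $\cO(-p)\oplus\cO(-p)\oplus\cO(1-p)$, with the tautological sections $a,b,c$ of the three summands. Let $\mathfrak P$ be its completion along the ideal $\mathfrak n=(p,a,b,c)$, which defines $\PP^1_k$. Let $\sigma$ be the Frobenius lift of $\mathfrak P$ which extends the one of $W$ and raises $s,t,a,b,c$ to their $p$-th powers. We define functions on $\mathfrak P$ by
$$\pi=p-as^p-bt^p,\qquad\varepsilon=c^2(st)^{p-1},\qquad E=\pi-\varepsilon.$$
Let $\mathfrak N\subset\mathfrak P$ be defined by $E=0$. As $E\equiv p$ modulo $(a,b,c)$, it is a regular formal scheme. Its reduced subscheme is $\PP^1_k$.

\begin{prop}\label{Pwindow}
There exists a morphism $\mathfrak N\to\cA_2$ which is not constant on $\PP^1_k$.
\end{prop}
{\bf Proof.} We first construct a vector bundle $M$ on $\mathfrak P$ with a perfect alternating form $\psi$, and a linear map $\Phi:M\to M^{(\sigma)}=\sigma^*M$ such that
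\begin{equation}\label{Esim}
\psi^{(\sigma)}(\Phi m,\Phi m')=E\,\psi(m,m').
\end{equation}

For $u,u'\in\cO^2$ let $[u,u']=u_1u_2'-u_2u_1'$. For $f\in\{\pi,\sigma(\pi)\}$ and $e\in\{1,p\}$, let $N(f,e)$ be the kernel of the surjection
$$\cO(e)\oplus\cO^2\to\cO(e),\qquad(u_0,u_1,u_2)\mapsto fu_0+s^eu_1+t^eu_2.$$
By forgetting $u_0$, we identify $N(f,e)$ with the sheaf of those $u\in\cO^2$ for which $f$ divides $s^eu_1+t^eu_2$. The alternating form $[u,u']/f$ on $N(f,e)$ is perfect. Indeed, on the chart $s=1$ the coordinates $u_0,u_2$ trivialize $N(f,e)$ and the form is $u_2u_0'-u_0u_2'$; the other chart is similar.

We have $N(\pi,1)^{(\sigma)}=N(\sigma(\pi),p)$. Moreover $\sigma(\pi)=\pi+\alpha s^p+\beta t^p$, where $\alpha=a-a^ps^{p^2-p}$ and $\beta=b-b^pt^{p^2-p}$. Therefore the rule
$$(u_0,u_1,u_2)\mapsto(u_0,u_1+\alpha u_0,u_2+\beta u_0)$$
identifies $N(\pi,1)^{(\sigma)}$ with $N(\pi,p)$. The local formula above shows that it respects the forms.

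We choose $z\in W^\times$ with $\sigma(z)=-z$ and we set
$$M=N(\pi,1)\oplus\cO^2,\qquad\psi((u,w),(u',w'))=z\bigl([u,u']/\pi-[w,w']\bigr).$$
Then $M^{(\sigma)}=N(\pi,p)\oplus\cO^2$, and $\psi^{(\sigma)}$ is given by the same formula with $-z$ in place of $z$. Let $\delta=\diag(ct^{p-1},cs^{p-1})$ and $\delta'=\diag(cs^{p-1},ct^{p-1})$. We define
$$\Phi(u,w)=(\delta u+\pi w,\;u+\delta'w).$$
The first component lies in $N(\pi,p)$ because
$$s^p(\delta u)_1+t^p(\delta u)_2=c(st)^{p-1}(su_1+tu_2).$$
We have $\det\delta=\det\delta'=\varepsilon$ and $[\delta u,w]=[u,\delta'w]$. Thus the mixed terms cancel in the following expression:
$$\frac{[\delta u+\pi w,\delta u'+\pi w']}{\pi}-[u+\delta'w,u'+\delta'w']=-E\Bigl(\frac{[u,u']}{\pi}-[w,w']\Bigr).$$
This proves (\ref{Esim}). It follows that $\Phi$ is injective and that its cokernel is annihilated by $E$. The cokernel has projective dimension at most $1$ over $\mathfrak P$. As $\mathfrak N$ is regular, the Auslander--Buchsbaum formula shows that it is locally free over $\mathfrak N$.

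Next we pass to $p$-divisible groups. Let $\Spf\fS$ be an affine open of $\mathfrak P$. With the ideal $E\fS$ and the map $\dot\sigma(Ef)=\sigma(f)$, the ring $\fS$ is a frame in the sense of \cite{VZ}, Definition 6. We set
$$P=M^{(\sigma)},\qquad Q=\Phi(M),\qquad\dot F(\Phi m)=1\otimes m,\qquad F(x)=\dot F(Ex).$$
As $P/Q$ is projective over $\fS/E\fS$, a normal decomposition exists and this is a window. By (\ref{Esim}) we have $\psi^{(\sigma)}(Q,Q)\subset E\fS$ and
$$\psi^{(\sigma)}(\dot Fx,\dot Fx')=\dot\sigma(\psi^{(\sigma)}(x,x'))\quad\text{for }x,x'\in Q.$$

Let $B=\fS/(E,\mathfrak n^i)$. The Frobenius lift defines a homomorphism $\varkappa:\fS\to W(B)$ which commutes with the Frobenius endomorphisms. We have $\varkappa(E)=V(\eta)$ for a unique $\eta\in W(B)$. In $W(B/\mathfrak n)$ the element $\varkappa(E)$ becomes $p=V(1)$, and so $\eta\in 1+W(\mathfrak nB)$. Base change along $\varkappa$ turns our window into a display over $B$, in which $\dot F(1\otimes x)=\eta\otimes\dot Fx$ for $x\in Q$ (cf. \cite{L1}, Section 2). The Frobenius $\sigma$ of $W(B)$ maps $W(\mathfrak n^jB)$ into $W(\mathfrak n^{j+1}B)$ for $j\ge 1$. Hence the product $\nu=\prod_{j\ge 0}\sigma^j(\eta)^{-1}$ is finite, and $\sigma(\nu)=\eta\nu$. It follows that $\nu$ times the base change of $\psi^{(\sigma)}$ is a perfect alternating form on the display. These constructions are functorial in $\fS$ and $i$.

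Modulo $(a,b,c)$ we have $\pi=E=p$, and $M$ is a subsheaf of $\cO^4$ which contains $p\cO^4$. There $\Phi$ is the restriction of the constant map $\Phi_0(u,w)=(pw,u)$, and $\psi$ is the restriction of a constant form on $\cO^4[1/p]$. As $\Phi_0^2=p$, our display over $\PP^1_k$ is isogenous to a constant display of slope $1/2$. In particular the displays over the rings $B$ and their duals are nilpotent.

Nilpotent displays are equivalent to formal $p$-divisible groups, compatibly with base change, and with duality when the dual is also nilpotent (cf. \cite{Z} and \cite{L2}). We thus get a principally quasi-polarized $p$-divisible group of height $4$ over $\mathfrak N$. Over $\PP^1_k$ it has a quasi-isogeny to a constant supersingular group which respects the quasi-polarizations. All quasi-polarized supersingular isocrystals of height $4$ over $k$ are isomorphic, so we can take the constant group to be that of a point of $\cA_2(k)$.

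By the rigidity of quasi-isogenies, these data define a morphism from $\mathfrak N$ to the corresponding Rapoport--Zink space. It is injective on $k$-valued points: the Dieudonn\'e lattice at $(s:t)$ is the sublattice of $W^4$ defined by $s^pu_1+t^pu_2\equiv 0$ modulo $p$. We compose it with the uniformization morphism to $\cA_2$ of \cite{RZ}, Chapter 6. The latter is formally unramified, and so it contracts no curve.\endproof

\begin{prop}\label{Pblow}
Let $R$ be exceptional and strictly henselian, of residue characteristic $p$. Let $Y$ be the blow-up of its closed point. There exists a morphism $\varphi:Y\to\cA_2$ which is not constant on the exceptional line. In particular, $\varphi|_U$ does not extend to $\Spec R$.
\end{prop}
{\bf Proof.} We write $p=a_0x^p+b_0y^p+c_0(xy)^{p-1}$. If $c_0\in\m$, then the last term lies in $(x^p,y^p)$ and we can take $c_0=0$. Otherwise we multiply $x$ by a $(p-1)$-th root of $c_0$ and we can take $c_0=1$. In both cases $c_0^2=c_0$.

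Regarding $x,y,a_0,b_0$ as variables, we get a homomorphism
$$\Z[x,y,a_0,b_0]/(p-a_0x^p-b_0y^p-c_0(xy)^{p-1})\to R.$$
Let $(R_0,\m_0)$ be the strict henselization of its source at the inverse image of $\m$. It is excellent, and there is a local homomorphism $R_0\to R$. The completion $\hat R_0$ is a $W$-algebra.

Let $Y_0\subset\PP^1_{R_0}$ be defined by $xt=ys$; thus $Y=Y_0\otimes_{R_0}R$. On $Y_0$ there is a section $e$ of $\cO(-1)$ with $x=es$ and $y=et$. The substitution
$$a=a_0e^p,\qquad b=b_0e^p,\qquad c=c_0e^{p-1}$$
maps $E$ to zero. Modulo each power of $\m_0$ both $e$ and $p$ are nilpotent. We therefore obtain compatible morphisms $Y_0\otimes R_0/\m_0^i\to\mathfrak N$, which for $i=1$ are the natural projection of a projective line onto $\PP^1_k$.

We compose them with the morphism of Proposition \ref{Pwindow}. By Grothendieck's existence theorem the composites come from a morphism $Y_0\otimes\hat R_0\to\cA_2$. By the approximation theorem of Artin and Popescu \cite{Po}, there is a morphism $Y_0\to\cA_2$ with the same restriction to the closed fibre. Its pull back to $Y$ is the required $\varphi$. If $\varphi|_U$ extended to $\Spec R$, then $\varphi$ would factor through $\Spec R$ and would contract the exceptional line.\endproof

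\subsection{Proofs of Theorems \ref{T1} (b) and \ref{T2} (b)}\label{Sb}

Let $A\to Y$ be the abelian surface defined by $\varphi$. The determinant $\lambda_A$ of its Hodge bundle has positive degree on the exceptional line.

We prove Theorem \ref{T1} (b); thus $p>2$. Let $\tilde A$ be the blow-up of $A$ along $A[2]$, with exceptional divisor $C$. Let $q:\tilde A\to X=\tilde A/\{\pm1\}$ be the quotient morphism. Then $X\to Y$ is a smooth family of Kummer surfaces. We have $q_*\cO=\cO\oplus\mathcal B^{-1}$ for a line bundle $\mathcal B$ with $q^*\mathcal B=\cO(C)$. Let $\mathcal L$ be a relatively ample line bundle on $A$ and let $\mathcal L'$ be the norm under $q$ of its pull back to $\tilde A$. We set $\xi=\mathcal L'^{\,m}\otimes\mathcal B^{-1}$. The line bundle $q^*\xi=(\mathcal L\otimes[-1]^*\mathcal L)^m(-C)$ is relatively ample for $m$ large, and hence so is $\xi$. Its degree is $m^2(\mathcal L'\cdot\mathcal L')-8$, which is prime to $p$ if we take $m$ divisible by $p$.

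Assume that $(X,\xi)_U$ extends to $(X',\xi')$ over $\Spec R$. As $Y$ is normal and schemes of isomorphisms are finite, we get $X\cong X'_Y$. So the direct image of $\Omega^2_{X/Y}$ is trivial on the exceptional line. But pull back of $2$-forms identifies this direct image with $\lambda_A$. This contradiction proves Theorem \ref{T1} (b).

We prove Theorem \ref{T2} (b). By (S1) it suffices to treat the $\GSpin$ model. As $\GSpin(\mathbb H^2\oplus\langle 2\rangle)=\GSp_4$, for a suitable $N$ prime to $p$ we have a morphism $\cA_{2,\Q}\to\cS_{\Q}$. It extends to $j:\cA_2\to\cS$ by the extension property of integral canonical models. By (\ref{Elam}), a positive power of $j^*\lambda$ is isomorphic over $\Q$ to a positive power of the Hodge line bundle of $\cA_2$. As $\cA_2$ is smooth over $\Z_{(p)}$, the two powers are also isomorphic on the special fibre. Thus $j\circ\varphi$ is not constant on the exceptional line, and its restriction to $U$ does not extend.\endproof

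\medskip\noindent
{\bf Remarks.} (a) Restricting $A$ or $X$ to the exceptional line shows that Corollary \ref{C2} fails for $\PP^1$. These are the classical families of Moret-Bailly and their Kummer surfaces.

(b) The punctured spectrum of $k[[x_1,\ldots,x_4]]/(x_1x_2-x_3x_4)$ maps onto $\PP^1_k$ by $(x_1:x_3)=(x_4:x_2)$. The pull backs of the families in (a) do not extend, as the image of $\PP^1_k$ in the moduli space lies in no affine open subscheme. Thus (ii) cannot be weakened to complete intersections of dimension $3$.

\begin{thebibliography}{AGHM}

\bibitem[AGHM]{AGHM} F. Andreatta, E. Goren, B. Howard, and K. Madapusi Pera, {\it Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. {\bf 187} (2018).

\bibitem[Bo]{Bo} R. Borcherds, {\it Automorphic forms on $O_{s+2,2}(\mathbb R)$ and infinite products}, Invent. Math. {\bf 120} (1995).

\bibitem[BKPS]{BKPS} R. Borcherds, L. Katzarkov, T. Pantev, and N. Shepherd-Barron, {\it Families of K3 surfaces}, J. Algebraic Geom. {\bf 7} (1998).

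\bibitem[BFF]{BFF} S. Boucksom, T. de Fernex, and C. Favre, {\it The volume of an isolated singularity}, Duke Math. J. {\bf 161} (2012).

\bibitem[BY]{BY} D. Bragg and Z. Yang, {\it Twisted derived equivalences and isogenies between K3 surfaces in positive characteristic}, Algebra Number Theory {\bf 17} (2023); arXiv:2102.01193.

\bibitem[DH]{DH} M. D'Addezio and P. van Hoften, {\it Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem[dJO]{dJO} A. J. de Jong and F. Oort, {\it On extending families of curves}, J. Algebraic Geom. {\bf 6} (1997).

\bibitem[De]{De} P. Deligne, {\it Rel\`evement des surfaces K3 en caract\'eristique nulle}, in Lecture Notes in Math. {\bf 868}, Springer, 1981.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, {\it Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fu]{Fu} W. Fulton, {\it Intersection theory}, second edition, Springer, 1998.

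\bibitem[GV]{GV} O. Gabber and A. Vasiu, {\it Purity for Barsotti--Tate groups in some mixed characteristic situations}, Algebr. Geom. {\bf 8} (2021); arXiv:1809.05141.

\bibitem[Ga]{Ga} F. Gatine, {\it Pointwise to global good reduction problems}, arXiv:2610.36291.

\bibitem[G1]{G1} A. Grothendieck, {\it Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. {\bf 2} (1966).

\bibitem[G2]{G2} A. Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem[KM]{KM} W. Kim and K. Madapusi Pera, {\it $2$-adic integral canonical models}, Forum Math. Sigma {\bf 4} (2016).

\bibitem[Ki]{Ki} M. Kisin, {\it Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[Ku]{Ku} S. Kudla, {\it Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. {\bf 86} (1997).

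\bibitem[L1]{L1} E. Lau, {\it Frames and finite group schemes over complete regular local rings}, Doc. Math. {\bf 15} (2010).

\bibitem[L2]{L2} E. Lau, {\it Smoothness of the truncated display functor}, J. Amer. Math. Soc. {\bf 26} (2013).

\bibitem[LM]{LM} C. Liedtke and Y. Matsumoto, {\it Good reduction of K3 surfaces}, Compos. Math. {\bf 154} (2018).

\bibitem[Li1]{Li1} J. Lipman, {\it Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES {\bf 36} (1969).

\bibitem[Li2]{Li2} J. Lipman, {\it Desingularization of two-dimensional schemes}, Ann. of Math. {\bf 107} (1978).

\bibitem[M1]{M1} K. Madapusi Pera, {\it The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. {\bf 201} (2015).

\bibitem[M2]{M2} K. Madapusi Pera, {\it Integral canonical models for Spin Shimura varieties}, Compos. Math. {\bf 152} (2016).

\bibitem[Mat]{Mat} Y. Matsumoto, {\it Good reduction criterion for K3 surfaces}, Math. Z. {\bf 279} (2015).

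\bibitem[Mau]{Mau} D. Maulik, {\it Supersingular K3 surfaces for large primes}, Duke Math. J. {\bf 163} (2014).

\bibitem[MB1]{MB1} L. Moret-Bailly, {\it Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque {\bf 86} (1981).

\bibitem[MB2]{MB2} L. Moret-Bailly, {\it Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque {\bf 129} (1985).

\bibitem[Ni]{Ni} V. Nikulin, {\it Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. {\bf 14} (1980).

\bibitem[Po]{Po} D. Popescu, {\it General N\'eron desingularization and approximation}, Nagoya Math. J. {\bf 104} (1986).

\bibitem[RZ]{RZ} M. Rapoport and T. Zink, {\it Period spaces for $p$-divisible groups}, Ann. of Math. Studies {\bf 141}, Princeton, 1996.

\bibitem[Ra]{Ra} M. Raynaud, {\it Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. {\bf 119}, Springer, 1970.

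\bibitem[RG]{RG} M. Raynaud and L. Gruson, {\it Crit\`eres de platitude et de projectivit\'e}, Invent. Math. {\bf 13} (1971).

\bibitem[Ri]{Ri} J. Rizov, {\it Moduli stacks of polarized K3 surfaces in mixed characteristic}, Serdica Math. J. {\bf 32} (2006).

\bibitem[Se]{Se} J.-P. Serre, {\it Prolongement de faisceaux analytiques coh\'erents}, Ann. Inst. Fourier {\bf 16} (1966).

\bibitem[VZ]{VZ} A. Vasiu and T. Zink, {\it Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. {\bf 15} (2010); arXiv:0909.0969.

\bibitem[Z]{Z} T. Zink, {\it The display of a formal $p$-divisible group}, Ast\'erisque {\bf 278} (2002).

\end{thebibliography}
\end{document}
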